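\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ch}{\operatorname{char}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathbb{Q}}

\newenvironment{proof}{\par\noindent{\bf Proof.}}{$\qed$\par\bigskip}
\newcommand{\qed}{\enspace\vrule height6pt width4pt depth2pt}

\begin{document}

\title{The semiprimitivity problem for group algebras reduces to amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Jacobson radical of the algebra $K[G]$ of an arbitrary group $G$ is
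studied, where the field $K$ has characteristic zero, or has characteristic
$p$ and $G$ has no elements of order $p$. It is proved that every nonzero ideal
contained in the radical has a nonzero element supported on an amenable
subgroup. Hence the semiprimitivity problem, and in particular the question
whether all rational group algebras are semiprimitive, is equivalent to its
special case for finitely generated amenable groups. In characteristic zero,
the radical is shown to vanish, with no assumption on subgroups, whenever $G$
has a nontrivial extremely proximal action or a finite dimensional complex
representation whose image is not virtually solvable.
\end{abstract}

\section{Introduction}

The radical of a semigroup algebra is usually studied by reduction to group
algebras. The algebras defined by permutation relations, introduced by Ced\'o,
Jespers and Okni\'nski in \cite{CJO1}, illustrate this well. For a subgroup $H$
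of $\Sym_n$, the relations
$$a_1a_2\cdots a_n=a_{\sigma(1)}a_{\sigma(2)}\cdots a_{\sigma(n)},
\qquad \sigma\in H,$$
define a monoid $S_n(H)$ and a group $G_n(H)$. In \cite{CJO2} the radical of
$K[S_n(\Alt_n)]$ is obtained from that of $K[G_n(\Alt_n)]$, which can be
computed because this group is finite over its centre. For a general
presentation no such description of the group is available, and one meets the
semiprimitivity problem for group algebras.

Call a group $G$ {\em nonmodular} over a field $K$ if $\ch(K)=0$, or if
$\ch(K)=p>0$ and $G$ has no elements of order $p$. The problem asks whether the
Jacobson radical $\J(K[G])$ is zero for every nonmodular $G$. The answer is
positive if $K$ is not algebraic over its prime field, by theorems of Amitsur
\cite{amitsur} and Passman \cite{passnil}. For the other fields, and notably
for $K=\Q$, it is known for special classes, such as solvable, locally finite
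or orderable groups; see \cite{passman}. Further classes come from theorems on
primitivity. Formanek's theorem on free products \cite{formanek} was extended
by Alexander and Nishinaka \cite{AN}, by Abbott and Dahmani \cite{AD} to
countable acylindrically hyperbolic groups without nontrivial finite normal
subgroups, and by Flores \cite{flores1} to countable groups with a
topologically free extremely proximal action (see also \cite{flores2}). All of
these groups have many free subgroups.

In this paper we prove a result that applies to every nonmodular group. We
first fix some terminology. Throughout, $K$ is a field, and $\gr(Y)$ is the
subgroup generated by a subset $Y$ of a group. A group is {\em $C^*$-simple} if
its reduced $C^*$-algebra is simple; the trivial group is allowed. An action of
$G$ by homeomorphisms on a Hausdorff space $X$ will be called {\em extremely
proximal} if for every closed set $C\neq X$ and every nonempty open set $U$
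there is $g\in G$ with $gC\subseteq U$. We do not require $X$ to be compact, or
the action to be faithful. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a group that is nonmodular over $K$.
\begin{itemize}
\item[(i)] If $I$ is a nonzero ideal of $K[G]$ contained in $\J(K[G])$, then
$I\cap K[A]\neq 0$ for some finitely generated amenable subgroup $A$ of $G$. In
particular, if $K[A]$ is semiprimitive for all such $A$, then $K[G]$ is
semiprimitive.
\item[(ii)] If $I$ is as in $(i)$ and $N$ is a normal subgroup such that $G/N$
is $C^*$-simple, then $I\cap K[N]\neq 0$.
\item[(iii)] Suppose that $\ch(K)=0$. Then $\J(K[G])=0$ in each of the
following cases:
\begin{itemize}
\item[(a)] $G$ has a $C^*$-simple quotient that contains a nonabelian free
subgroup;
\item[(b)] $G$ has an extremely proximal action on a space with at least three
points.
\end{itemize}
\end{itemize}
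\end{theorem}

So, over any given field, the semiprimitivity problem has a positive answer if
and only if it has one for finitely generated amenable groups. We do not settle
this remaining case. The theorem does, however, give the following
unconditional results.

\begin{corollary}\label{cor}
Suppose that $\ch(K)=0$. Then $K[G]$ is semiprimitive in each of the following
cases.
\begin{itemize}
\item[(i)] Every finitely generated amenable subgroup of $G$ is elementary
amenable or residually finite.
\item[(ii)] $G$ has a finite dimensional complex representation whose image is
not virtually solvable.
\item[(iii)] $G$ maps onto an amalgamated product $A*_CB$ with $[A:C]\geq 2$
and $[B:C]\geq 3$.
\item[(iv)] $G=G_n(H)$ for an intransitive subgroup $H$ of $\Sym_n$.
\end{itemize}
\end{corollary}

In $(ii)$ and $(iii)$ the kernel is arbitrary. Part $(iv)$ is the counterpart
for groups, in characteristic zero, of \cite[Corollary~2.2]{CJO2}.

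The proof has three ingredients. In Section~\ref{expand} we construct matrices
over the radical that enlarge supports. Since elements of the radical may have
large annihilators, supports are counted modulo an ascending chain of
annihilators, and the outcome is a nilpotency statement. This leads to part
$(ii)$ of the theorem. Part $(i)$ is then obtained by a minimality argument
that uses all stabilizers of finite subsets of the Furstenberg boundary at the
same time. Part $(iii)$ depends on a computation of signatures, given in
Section~\ref{free}.

\section{General results}

Let $L$ be a subgroup of a group $G$. We write $a^g=g^{-1}ag$, and we denote by
$\pi_L\colon K[G]\longrightarrow K[L]$ the map that deletes the terms outside
$L$. It is a homomorphism of $K[L]$-bimodules. We put
$$D(L)=\{ g\in G\mid [L:C_L(g)]<\infty\}.$$
This is a subgroup of $G$ normalized by $L$. Two standard facts will be used
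freely: $\J(K[G])\cap K[L]\subseteq \J(K[L])$ \cite[Section~7.1]{passman}, and
the algebra of a nonmodular group has no nonzero nil ideals
\cite[Section~2.3]{passman}.

Let $R(G)$ be the largest amenable normal subgroup of $G$. The Furstenberg
boundary $\partial G$ is a compact Hausdorff space on which $G$ acts by
homeomorphisms. We only need the following properties, all of which can be
found in \cite{BKKO} (see Propositions~2.7 and~2.8, Section~3 and Theorem~1.4
there). Property (B4) is due to Kalantar and Kennedy \cite{KK}.
\begin{itemize}
\item[(B1)] The stabilizer of every point of $\partial G$ is amenable, the
kernel of the action is $R(G)$, and $\partial(G/R(G))=\partial G$.
\item[(B2)] The set of fixed points of every $g\in G$ is open in $\partial G$.
\item[(B3)] For every nonempty open $U\subseteq\partial G$ and every
$\varepsilon>0$ there is a finite set $T\subseteq G$ such that each Radon
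probability measure $\mu$ on $\partial G$ satisfies
$\mu(t^{-1}U)>1-\varepsilon$ for some $t\in T$.
\item[(B4)] $G$ is $C^*$-simple if and only if it acts freely on $\partial G$.
In this case $R(G)$ is trivial.
\item[(B5)] If $N$ is normal in $G$, then $G$ is $C^*$-simple if and only if
both $N$ and $C_G(N)$ are $C^*$-simple.
\end{itemize}

The first two lemmas are versions of the classical $\Delta$-methods
\cite[Chapter~4]{passman}. We prove them because we need subgroups that are not
normal.

\begin{lemma}\label{delta}
Let $L$ be a subgroup of $G$ such that $K[L]$ is semiprime. Let
$0\neq b\in K[L]$, $g\in G$ and $c\in gK[L]$. Suppose that $cxb=bxc$ for all
$x\in L$, and that $bxc\neq 0$ whenever $bxb\neq 0$. Then
$gL\cap D(L)\neq\emptyset$.
\end{lemma}

\begin{proof}
Call a subset of $L$ small if it is covered by finitely many right cosets of
subgroups of infinite index. By B.~H.~Neumann's lemma $L$ is not small, and
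hence no coset of a subgroup of finite index is small. If
$u\in G\setminus D(L)$ and $v\in G$, then $\{x\in L\mid u^x=v\}$ is empty or a
right coset of $C_L(u)$, so it is small.

Suppose that $gL\cap D(L)=\emptyset$. Then also $LgL\cap D(L)=\emptyset$. If
$bxb\neq0$, then $cxb=bxc\neq 0$. So $vxu=u'xv'$ for some $u,u'\in\supp(b)$ and
$v,v'\in\supp(c)$. This means that $(u'^{-1}v)^x=v'u^{-1}$, where
$u'^{-1}v\in LgL$. Therefore $\{x\in L\mid bxb\neq 0\}$ is small. Fix
$h\in\supp(b)$ and put $a=h^{-1}b$. The set $\{x\in L\mid axa\neq0\}$ is a
right translate of the previous one, so it is small as well.

The subgroup $\Delta=D(L)\cap L$ is normal in $L$, and $a_0=\pi_\Delta(a)$ is
nonzero because $1\in\supp(a)$. Since $K[L]$ is semiprime, $a_0ya_0\neq0$ for
some $y\in L$. Then $\pi_\Delta(a_0^ya)=a_0^ya_0\neq0$, so $a_0^ya\neq 0$. Let
$C$ be the centralizer of $\supp(a_0)$ in $L$, which has finite index. For
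$x\in Cy$ we have
$$x^{-1}axa=a_0^ya+(a-a_0)^xa.$$
If this is zero, then $u^x$ lies in the finite set
$\supp(a_0^ya)\supp(a)^{-1}$ for some $u\in\supp(a)\setminus D(L)$. Hence
$\{x\in Cy\mid axa=0\}$ is small. It follows that $Cy$ is small, a
contradiction.
\end{proof}

\begin{lemma}\label{cut}
Let $G$ be nonmodular and let $I$ be an ideal of $K[G]$. Let
$g_1=1,g_2,\dots,g_n$ lie in different left cosets of a subgroup $L_0$, and put
$L=\bigcap_{i} g_iL_0g_i^{-1}$. Suppose that
$$I\cap\sum_{i=1}^n g_iK[L]\neq0\quad\mbox{and}\quad
I\cap\sum_{i\neq j}g_iK[L_0]=0\quad\mbox{for } j=1,\dots,n.$$
Then $g_iL\cap D(L)\neq\emptyset$ for every $i$.
\end{lemma}

\begin{proof}
Put $I_0=I\cap\bigoplus_i g_iK[L_0]$. By hypothesis, all $n$ components of a
nonzero element of $I_0$ are nonzero. Choose $0\neq\beta=\sum_i g_ib_i\in I$
with $b_i\in K[L]$, and let $b=b_1$. Then $b\neq 0$. Let $x\in L$. Since
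$Lg_i\subseteq g_iL_0$, both $\beta xb$ and $bx\beta$ belong to $I_0$. Both
have first component $bxb$, so they are equal. For $c=g_ib_i$, a comparison of
the $i$th components gives $cxb=bxc$. If $bxb\neq0$, then $bx\beta\neq0$ and
hence $bxc\neq0$. Now apply Lemma~\ref{delta}.
\end{proof}

\begin{lemma}\label{noeth}
Let $N$ be a normal subgroup of $G$, and let $\Gamma$ be the subgroup generated
by the $N$-conjugates of finitely many elements of $D(N)$.
\begin{itemize}
\item[(i)] For every $a\in K[N]$, the left $K[\Gamma\cap N]$-module generated
by $\{a^\gamma\mid\gamma\in\Gamma\}$ is finitely generated.
\item[(ii)] The image of $\Gamma$ in $\Aut(N)$ is abelian-by-finite.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\Gamma$ is generated by a finite set $\Theta=\Theta^{-1}$ that is
invariant under conjugation by $N$. So $N_0=C_N(\Gamma)$ is a normal subgroup
of finite index in $N$.

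$(i)$ For $x\in N$ and $d\in\Theta$ we have
$x^{-1}x^d=(d^{-1})^xd\in N\cap\Theta\Theta$. These elements form a finite
$N$-invariant set, so they generate a normal subgroup $Z$ of $N$ with
$Z\subseteq\Gamma\cap N$. The group $Z$ is finitely generated, and $Z\cap N_0$
is a central subgroup of finite index in $Z$. Hence $K[Z]$ is noetherian. By
induction on the length of $\gamma\in\Gamma$, we get $x^\gamma\in Zx$ for all
$x\in N$. Thus all $a^\gamma$ lie in the noetherian left $K[Z]$-module
$\sum_{x\in\supp(a)}K[Z]x$. They are therefore $K[Z]$-linear combinations of
finitely many of them.

$(ii)$ A subgroup of finite index in $\Gamma$ acts trivially on the finite
group $N/N_0$. The automorphisms of $N$ that are trivial both on $N_0$ and on
$N/N_0$ form an abelian group, and the assertion follows.
\end{proof}

\section{Matrices that enlarge supports}\label{expand}

In this section $K$ is any field, $N$ is a normal subgroup of $G$, $Q=G/N$, and
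$\Gamma$ is a subgroup such that $G=\Gamma N$. By a {\em graded module} we mean
a left $K[\Gamma]$-module $V=\bigoplus_{y\in Q}V_y$ such that
$\gamma V_y=V_{\gamma y}$ for all $\gamma\in\Gamma$ and $y\in Q$. For a column
$v\in V^m$ we write $v=\sum_y v_y$ with $v_y\in V_y^m$, and we denote by $|v|$
the number of $y\in Q$ such that $v_y\neq0$.

Bartholdi \cite{bartholdi} showed that over the algebra of a nonamenable group
there are injective matrices with fewer rows than columns. The next lemma is a
quantitative form of this fact. Its proof uses the kind of counting that is
familiar from expander codes \cite{SS}.

\begin{lemma}\label{matrices}
Suppose that $Q$ is not amenable. Then there is $m\geq1$ with the following
property. For every $l\geq1$ and $c>0$ there exist
$F_1,\dots,F_l\in M_m(K[\Gamma])$ such that
$$|F_1v_1+\cdots+F_lv_l|\geq c\,(|v_1|+\cdots+|v_l|)$$
for every graded module $V$ and all $v_1,\dots,v_l\in V^m$.
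\end{lemma}

\begin{proof}
By Kesten's theorem \cite{kesten}, the average of some finite subset of $Q$ has
norm less than $1$ as an operator on $\ell^2(Q)$. Taking a power of it, we find
$t_1,\dots,t_d\in\Gamma$, not necessarily different, such that
$t_1+\cdots+t_d$ has norm at most $d/8$ on $\ell^2(Q)$. After repeating the
list eight times we may assume that $d=8k$. For a finite set $Y\subseteq Q$ and
$z\in Q$, let $\nu_Y(z)$ be the number of $i$ such that $z\in t_iY$. The bound
on the norm gives
\begin{equation}\label{load}
\sum_{z\in Q}\nu_Y(z)^2\leq k^2|Y|.
\end{equation}

Let $K'$ be a finite extension of $K$ that contains $d$ different elements
$\lambda_1,\dots,\lambda_d$, and put $V'=K'\otimes_KV$. For
$v=(v^{(0)},\dots,v^{(2k-1)})\in (V')^{2k}$ define
$$w_i=t_i\sum_{j=0}^{2k-1}\lambda_i^jv^{(j)}\quad(1\leq i\leq d),\qquad
Ev=\Big(\sum_{i=1}^d\lambda_i^jw_i\Big)_{0\leq j<k}\in (V')^k.$$
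We claim that $|Ev|\geq5|v|$. Let $Y=\{y\in Q\mid v_y\neq0\}$. A nonzero
polynomial of degree less than $2k$ with coefficients in $V'$ has fewer than
$2k$ roots in $K'$. So there are at least $6k|Y|$ pairs $(i,y)$, with $y\in Y$,
such that $(w_i)_{t_iy}\neq0$. By (\ref{load}), at most $k|Y|$ pairs $(i,y)$
satisfy $\nu_Y(t_iy)>k$. Discard these. At least $5k|Y|$ pairs remain, and each
$z\in Q$ equals $t_iy$ for at most $k$ of them. Hence there are at least $5|Y|$
elements $z$ for which the number of $i$ with $(w_i)_z\neq0$ lies between $1$
and $k$. Any $k$ of the vectors $(1,\lambda_i,\dots,\lambda_i^{k-1})$ are
linearly independent, so $(Ev)_z\neq0$ for each such $z$. This proves the
claim.

Put $m=k[K':K]$. A basis of $K'$ over $K$ identifies $(V')^k$ with $V^m$,
without changing supports. Then $E$ becomes a pair of matrices
$E_0,E_1\in M_m(K[\Gamma])$, independent of $V$, and
$$|E_0u+E_1u'|\geq5\max(|u|,|u'|)\geq2(|u|+|u'|)$$
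for all $u,u'\in V^m$. Choose $q$ such that $2^q\geq\max(l,c)$, and let
$F_1,\dots,F_l$ be the values of $l$ different words of length $q$ in
$E_0,E_1$. Induction on the length of the words gives the required inequality,
with $2^q$ in place of $c$.
\end{proof}

Counting supports is also the basis of the proofs of primitivity in
\cite{formanek,AN}, and the use of (B3) below is an analogue of the averaging
argument of Powers \cite{powers}.

\begin{proposition}\label{nil}
Suppose that $Q$ is nontrivial and $C^*$-simple. Suppose also that, for every
$a\in K[N]$, the left $K[\Gamma\cap N]$-module generated by
$\{a^\gamma\mid\gamma\in\Gamma\}$ is finitely generated. Then
$\pi_N(\J(K[G]))$ is a nil ideal of $K[N]$. In particular, if $G$ is
nonmodular, then $\J(K[G])=0$.
\end{proposition}

\begin{proof}
Let $0\neq\alpha\in\J(K[G])$. Write $\alpha=\sum_ia_i\gamma_i$, where
$a_i\in K[N]$ and the $\gamma_i\in\Gamma$ lie in different cosets of $N$. Let
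$W$ be the linear span of $\pi_N(\Gamma\alpha\Gamma)$. Equivalently, $W$ is
spanned by the elements $a_i^\gamma x=xa_i^{\gamma x}$, with $\gamma\in\Gamma$
and $x\in\Gamma\cap N$. So $W$ is a $K[\Gamma\cap N]$-bimodule, it is invariant
under conjugation by $\Gamma$, and by hypothesis it is finitely generated as a
left module. Choose $\alpha_1,\dots,\alpha_r\in\Gamma\alpha\Gamma$ such that
the elements $w_j=\pi_N(\alpha_j)$ generate this left module. Then
\begin{equation}\label{gens}
W^{k+1}=W^kw_1+\cdots+W^kw_r\qquad(k\geq1).
\end{equation}
Note that the component of $\alpha_j$ in any coset of $N$ has the form
$\gamma w$, with $\gamma\in\Gamma$ and $w\in W$. We shall prove that $W$ is
nilpotent.

For $k\geq1$ put $R_k=\{u\in K[G]\mid W^ku=0\}$. This subspace is homogeneous
for the natural $Q$-gradation of $K[G]$, and
\begin{equation}\label{chain}
\Gamma R_k=R_k,\qquad R_k\subseteq R_{k+1},\qquad WR_{k+1}\subseteq R_k.
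\end{equation}
So $K[G]/R_k$ is a graded module. By (B4), $Q$ is not amenable; let $m$ be as
in Lemma~\ref{matrices}. For $v\in K[G]^m$ let $|v|_k$ be the number of
$y\in Q$ such that $v_y\notin R_k^m$, where $R_k^m$ denotes the set of columns
with entries in $R_k$.

We claim that there is a finite set $T\subseteq\Gamma$ such that
\begin{equation}\label{detect}
\max_{1\leq j\leq r,\ t\in T}|\alpha_jtv|_k\geq\frac{|v|_{k+1}}{2r}
\end{equation}
for all $k\geq1$ and $v\in K[G]^m$. Let $P\subseteq Q$ be the finite set of
nontrivial cosets that meet the support of some $\alpha_j$. Fix
$\xi\in\partial Q$. Since $Q$ acts freely, $\xi$ has an open neighbourhood $U$
such that $pU\cap U=\emptyset$ for all $p\in P$. Put
$$\Omega=\{y\in Q\mid y\xi\in U\},\qquad \varepsilon=\frac{1}{2r(|P|+1)}.$$
Then $p\Omega\cap\Omega=\emptyset$ for $p\in P$. We apply (B3) to the measures
$|Y|^{-1}\sum_{y\in Y}\delta_{y\xi}$. This yields a finite set
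$T\subseteq\Gamma$ such that, for every finite $Y\subseteq Q$, there is
$t\in T$ with $|tY\setminus\Omega|\leq\varepsilon|Y|$.

Given $v$ and $k$, we may thus choose $t\in T$ so that, for $u=tv$ and
$Y=\{y\mid u_y\notin R_{k+1}^m\}$, we have $|Y|=|v|_{k+1}$ and
$|Y\setminus\Omega|\leq\varepsilon|Y|$. By (\ref{gens}), for every $y\in Y$
there is $j$ with $w_ju_y\notin R_k^m$. So one and the same $j$ has this
property for all $y$ in a subset $Y'$ with $|Y'|\geq|Y|/r$. Let
$$y\in (Y'\cap\Omega)\setminus P(Y\setminus\Omega).$$
If $p\in P$, then $p^{-1}y$ lies neither in $\Omega$ nor in
$Y\setminus\Omega$. Hence $u_{p^{-1}y}\in R_{k+1}^m$. By (\ref{chain}), it
follows that $(\alpha_ju)_y-w_ju_y\in R_k^m$, and so
$(\alpha_ju)_y\notin R_k^m$. The number of such $y$ is at least
$|Y|/r-(|P|+1)\varepsilon|Y|=|Y|/(2r)$. This proves (\ref{detect}).

Let $F_{j,t}$, for $1\leq j\leq r$ and $t\in T$, be matrices as in
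Lemma~\ref{matrices} with $c=6r$, and put $\Phi=\sum_{j,t}F_{j,t}\alpha_jt$.
That lemma, applied to $K[G]/R_k$, and (\ref{detect}) give
$$|\Phi v|_k\geq3|v|_{k+1}$$
for all $k$ and $v$. The entries of $\Phi$ lie in $\J(K[G])$, so $1-\Phi$ is
invertible. Let $v\in K[G]^m$ satisfy $v-\Phi v=e$, where $e$ is the column
with entries $1,0,\dots,0$. Then
$$|v|_k\geq|\Phi v|_k-1\geq3|v|_{k+1}-1$$
for all $k$. The nonnegative integers $|v|_k$ do not increase with $k$, so
$|v|_k=|v|_{k+1}$ for some $k$. For this $k$ the inequality forces $|v|_k=0$,
that is, $v\in R_k^m$. By (\ref{chain}), also $\Phi v\in R_k^m$. Hence
$1\in R_k$, and $W^k=0$.

Since $\pi_N(\alpha)\in W$, the ideal $\pi_N(\J(K[G]))$ of $K[N]$ is nil. It is
nonzero if $\J(K[G])$ is nonzero, because every nonzero ideal has an element
with $1$ in its support. The last assertion follows.
\end{proof}

\section{Free subgroups and signatures}\label{free}

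In this section $K=\Q$. Let $f_1,f_2\in G$, and regard
$S=\{f_1,f_1^{-1},f_2,f_2^{-1}\}$ as a set of four letters. For
$\alpha\in\Q[G]$, let $B(\alpha)$ be the $S\times S$ matrix with entries
$$B(\alpha)_{s,t}=\left\{\begin{array}{ll}
s\alpha&\quad\mbox{if } t\neq s^{-1},\\
0&\quad\mbox{if } t=s^{-1}.\end{array}\right.$$
The $(s,t)$-entry of $B(\alpha)^k$ is the sum of the products
$s_1\alpha s_2\alpha\cdots s_k\alpha$ over all reduced words $s_1\cdots s_kt$
with $s_1=s$. This is a weighted version of Hashimoto's nonbacktracking matrix.
The factorization of it used in Lemma~\ref{signature} is familiar from the
theory of the Ihara zeta function \cite{bass}.

\begin{lemma}\label{pingpong}
Let $G$ act on a set $X$, let $U\subseteq X$, and let $L$ be the pointwise
stabilizer of $U$. Suppose that there are pairwise disjoint subsets
$U_s\subseteq U$, for $s\in S$, and a point $\xi\in U\setminus\bigcup_sU_s$,
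such that
$$s(X\setminus U_{s^{-1}})\subseteq U_s\qquad(s\in S).$$
Let $\alpha\in\J(\Q[G])$ be such that $gU\cap U=\emptyset$ for all
$g\in\supp(\alpha)\setminus L$. Then $B(\pi_L(\alpha))$ is nilpotent.
\end{lemma}

\begin{proof}
Let $s_1\cdots s_k$ be a reduced word, let
$g_1,\dots,g_k\in\supp(\alpha)\cup\{1\}$, and put
$\eta=s_1g_1\cdots s_kg_k\xi$. If $k\geq 1$, then $\eta\in U_{s_1}$. Indeed, by
induction, $\eta'=s_2g_2\cdots s_kg_k\xi$ is equal to $\xi$ or lies in
$U_{s_2}$. So $\eta'\in U\setminus U_{s_1^{-1}}$. The point $g_1\eta'$ is equal
to $\eta'$ or lies outside $U$. In both cases it is not in $U_{s_1^{-1}}$, and
hence $\eta\in U_{s_1}$.

Next we claim that, if $\eta=w\xi$ for a reduced word $w$, then
$w=s_1\cdots s_k$ and all $g_i$ lie in $L$. For $k=0$ this holds because
$\xi\notin\bigcup_sU_s$. Let $k\geq1$. By the previous paragraph $w=s_1w'$ for
a shorter reduced word $w'$. Then $g_1\eta'=w'\xi\in U$, so $g_1\in L$ and
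$\eta'=w'\xi$. The claim follows by induction.

Let $G_\xi$ be the stabilizer of $\xi$ and put $\beta=\pi_L(\alpha)$. By the
claim, different reduced words $w$ give different cosets $wG_\xi$. Moreover,
$B(\alpha)^k$ and $B(\beta)^k$ have the same terms in $wG_\xi$, and they have
no such terms unless $w$ has length $k$. All terms of $B(\beta)^k$ lie in
cosets of this form.

Let $\lambda>0$ be a rational number so small that
$\sum_{k\geq 0}\lambda^kB(\alpha)^k$ converges absolutely in $M_4(\ell^1(G))$.
The sum is the inverse of $1-\lambda B(\alpha)$. Since $\alpha\in\J(\Q[G])$,
this inverse lies in $M_4(\Q[G])$, so it has terms in only finitely many of the
cosets $wG_\xi$. If $w$ has length $k$, its terms in $wG_\xi$ are those of
$\lambda^kB(\beta)^k$. Hence $B(\beta)^k=0$ for large $k$.
\end{proof}

We now regard $\Q[G]$ as a $*$-subalgebra of the group von Neumann algebra
$\mathcal{N}(G)$, which has the faithful normal trace $\tau$ given by the
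coefficient of $1$. Call $\beta\in\Q[G]$ {\em large} if it is a positive
operator whose support projection $p$ satisfies
$$\tau(zp)>\frac23\,\tau(z)$$
for some central projection $z\in\mathcal{N}(G)$.

\begin{lemma}\label{signature}
Let $L$ be a subgroup of $G$.
\begin{itemize}
\item[(i)] If $0\neq b\in\Q[G]$, then $\sum_{g\in F}(b^*b)^g$ is large for some
finite $F\subseteq G$.
\item[(ii)] If $\alpha$ is large, then $\pi_L(\alpha)$ is large.
\item[(iii)] If $\beta$ is large, then $B(\beta)$ is not nilpotent.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $p_0\neq 0$ be the support projection of $b^*b$. The support
projection of the sum is $\bigvee_{g\in F}p_0^g$. As $F$ grows, these
projections increase to $z=\bigvee_{g\in G}p_0^g$. The projection $z$ commutes
with $G$, so it is central. The assertion follows because $\tau$ is normal.

$(ii)$ The map $\pi_L$ is the restriction of the trace preserving conditional
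expectation onto $\mathcal{N}(L)$. So $\beta=\pi_L(\alpha)$ is positive. Its
support projection $p$ lies in $\mathcal{N}(L)$, and
$$\tau((1-p)\alpha(1-p))=\tau((1-p)\beta(1-p))=0.$$
Hence $\alpha(1-p)=0$, so $p$ dominates the support projection of $\alpha$.

$(iii)$ We work in $M_4(\mathcal{N}(G))$, with the trace $\Tr$ obtained by
summing $\tau$ over the diagonal. Elements of $\mathcal{N}(G)$ are identified
with scalar matrices. Let $\iota$ be the matrix with entry $s$ in position
$(s,s^{-1})$, for $s\in S$, and with zeros elsewhere. Let $C$ be the real
matrix with zeros on the diagonal and ones elsewhere. Then
$$\iota^*=\iota,\qquad\iota^2=1,\qquad B(\beta)=\iota\beta C.$$

Suppose that $B(\beta)$ is nilpotent. Then the self-adjoint matrix
$$h(\lambda)=\iota-\lambda\beta C=\iota\,(1-\lambda B(\beta))$$
is invertible for every real $\lambda$. So its spectral projection $e(\lambda)$
for the positive half-line is norm continuous in $\lambda$. Let $p$ and $z$ be
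as in the definition of a large element. Projections at distance less than $1$
have the same trace, so $\Tr(ze(\lambda))$ does not depend on $\lambda$. Since
$e(0)=(1+\iota)/2$ and $\iota$ has zero diagonal, we get
\begin{equation}\label{sig}
\Tr(ze(\lambda))=2\tau(z)\quad\mbox{for all real }\lambda.
\end{equation}

The matrix $C$ has eigenvalue $-1$ with multiplicity three. Let
$f\in M_4(\mathbb{R})$ be the orthogonal projection onto the eigenspace. For
$\delta>0$, let $p_\delta$ be the spectral projection of $\beta$ for
$[\delta,\infty)$. Then $q=zp_\delta f$ is a projection, and
$$qh(\lambda)q=q\iota q+\lambda\beta q\geq(\lambda\delta-1)q
\qquad(\lambda>0).$$
Take $\lambda>1/\delta$. The form defined by $h(\lambda)$ is positive definite
on the range of $q$ and negative definite on the range of $z-ze(\lambda)$. So
these two subprojections of $z$ have zero intersection. It follows that
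$\Tr(q)+\Tr(z-ze(\lambda))\leq\Tr(z)$. By (\ref{sig}),
$$3\tau(zp_\delta)=\Tr(q)\leq\Tr(ze(\lambda))=2\tau(z).$$
Letting $\delta$ tend to $0$, we obtain $3\tau(zp)\leq2\tau(z)$, a
contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We begin with $(ii)$, because the other two parts depend on it.

\medskip
{\it Proof of $(ii)$.} Choose a nonzero $\alpha\in I$ whose support meets the
least possible number $n$ of cosets of $N$, and suppose that $n\geq2$. After
multiplying by a group element, we may assume that these cosets are
$g_1N,\dots,g_nN$ with $g_1=1$. By Lemma~\ref{cut}, with $L_0=L=N$, the $g_i$
can be chosen in $D=D(N)$. Let $\Gamma_0$ be the subgroup generated by their
$N$-conjugates, and put
$$C=C_G(N),\qquad\Gamma=\Gamma_0C,\qquad G_1=\Gamma N.$$
Then $\alpha\in\J(K[G])\cap K[G_1]\subseteq\J(K[G_1])$. We shall check that
$G_1$, $N$ and $\Gamma$ satisfy the hypotheses of Proposition~\ref{nil}, which
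will give a contradiction.

The $\Gamma$-conjugates of an element of $K[N]$ are the same as its
$\Gamma_0$-conjugates. So the hypothesis on finite generation follows from
Lemma~\ref{noeth}$(i)$.

Denote images in $G/N$ by bars. The subgroups $C\subseteq D$ are normal in $G$,
so $\overline{C}$ and $\overline{D}$ are $C^*$-simple by (B5). By
Lemma~\ref{noeth}$(ii)$, the group $D/C$ is locally abelian-by-finite. Hence
$\overline{D}/\overline{C}$ is amenable. The centralizer of $\overline{C}$ in
$\overline{D}$ is normal in $\overline{D}$, and it is an extension of the
centre of $\overline{C}$ by a subgroup of $\overline{D}/\overline{C}$. It is
therefore amenable, and by (B4) it is trivial. Since
$\overline{C}\subseteq\overline{G_1}\subseteq\overline{D}$, property (B5) now
shows that $\overline{G_1}$ is $C^*$-simple. It is nontrivial because $n\geq2$.
By Proposition~\ref{nil}, $\J(K[G_1])=0$, a contradiction. So $n=1$, and $(ii)$
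follows.

\medskip
{\it Proof of $(i)$.} Consider all triples $(G_1,N,\alpha)$, where $G_1$ is a
subgroup of $G$, $N$ is an amenable normal subgroup of $G_1$, and
$0\neq\alpha\in I\cap K[G_1]$. Such triples exist, since $N$ may be trivial.
Choose one for which the number $n$ of cosets of $N$ that meet $\supp(\alpha)$
is minimal. We may assume that
$$\alpha=g_1a_1+\cdots+g_na_n,\qquad g_1=1,\quad g_i\in G_1,\quad a_i\in K[N].$$
If $n=1$, then $A=\gr(\supp(\alpha))$ is as required. Suppose that $n\geq2$.

Replace $G$ by $\gr(g_1,\dots,g_n)N$, replace $I$ by its intersection with the
algebra of this group, and then replace $N$ by the larger group $R(G)$. The new
$I$ is still an ideal contained in $\J(K[G])$. Every triple for the new pair
$G,I$ is a triple for the old one. So $n$ is still minimal, and in particular
the $g_i$ still lie in different cosets of $N$. We now have
\begin{equation}\label{gen}
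G=\gr(g_1,\dots,g_n)N,\qquad N=R(G).
\end{equation}
We shall prove that $G/N$ is $C^*$-simple.

For a finite nonempty set $Y\subseteq\partial G$, let $G_Y$ be its pointwise
stabilizer. Let $\mathcal{F}$ be the family of all subgroups $L$ such that, for
some $Y$,
$$N\subseteq L\subseteq G_Y\quad\mbox{and}\quad[G_Y:L]<\infty.$$
This family is closed under conjugation and under finite intersections. By
(B1), its members are amenable and their intersection is $N$.

Call a set $\Lambda\subseteq\{1,\dots,n\}$ admissible if
$$I\cap\sum_{i\in\Lambda}g_iK[L]\neq0\quad\mbox{for every }L\in\mathcal{F}.$$
The element $\alpha$ shows that $\{1,\dots,n\}$ is admissible. Let $\Lambda$ be
a minimal admissible set; it is not empty. For $j\in\Lambda$, multiplying
$\alpha$ and all the $g_i$ on the left by $g_j^{-1}$ affects neither
admissibility nor (\ref{gen}). So, after renumbering, we may assume that
$\Lambda=\{1,\dots,l\}$ and $g_1=1$.

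Each set $\Lambda\setminus\{j\}$, with $j\in\Lambda$, violates the condition of
admissibility for some member of $\mathcal{F}$, and then for all smaller
members. Also, each $g_i^{-1}g_j$ with $i\neq j$ lies outside some member of
$\mathcal{F}$. Taking a finite intersection, we find $L_0\in\mathcal{F}$ such
that the cosets $g_1L_0,\dots,g_lL_0$ are different and
$$I\cap\sum_{i\in\Lambda\setminus\{j\}}g_iK[L_0]=0\qquad(j\in\Lambda).$$
The group $L_1=\bigcap_{i\in\Lambda}g_iL_0g_i^{-1}$ belongs to $\mathcal{F}$,
and $\Lambda$ is admissible. So Lemma~\ref{cut} applies, and it provides
elements
$$d_i\in g_iL_1\cap D(L_1)\qquad(i\in\Lambda).$$
There is a normal subgroup $L_2$ of finite index in $L_1$ that is centralized
by $d_1,\dots,d_l$. Since $g_i\in d_iL_1$, the elements $g_1,\dots,g_l$
normalize $L_2$, and hence they normalize $L=L_2N$. As $L$ has finite index in
$L_1$, it belongs to $\mathcal{F}$. Using admissibility once more, we get a
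nonzero element
$$\beta\in I\cap\sum_{i=1}^lg_iK[L].$$
Now $(\gr(g_1,\dots,g_l)L,\,L,\,\beta)$ is one of our triples, and
$\supp(\beta)$ meets at most $l$ cosets of $L$. The minimality of $n$ gives
$l=n$. By (\ref{gen}), the amenable group $L$ is then normal in $G$, and
therefore $L=N$.

Thus $N$ has finite index in some $G_Y$. Since $N$ is the kernel of the action
on $\partial G$, we may add finitely many points to $Y$ so that $G_Y=N$.
Suppose that $g\in G$ has a fixed point in $\partial G$. By (B2), its set $U$
of fixed points is open. Apply (B3) to the uniform measure on $Y$, with
$\varepsilon=1/|Y|$. We obtain $t\in G$ such that $tY\subseteq U$. Then
$g^t\in G_Y=N$, so $g\in N$. Hence $G/N$ acts freely on
$\partial G=\partial(G/N)$, and by (B4) it is $C^*$-simple.

By $(ii)$, $I\cap K[N]\neq0$. This contradicts $n\geq2$, and the first
assertion of $(i)$ follows. The second one is a consequence of the inclusion
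$\J(K[G])\cap K[A]\subseteq\J(K[A])$.

\medskip
{\it Proof of $(iii)$.} If $\Q[G]$ is semiprimitive, then so is $K[G]$ for
every field $K$ of characteristic zero \cite{amitsur}. So suppose that
$\J(\Q[G])\neq0$. It is enough to find a large element $\alpha$ and an action
that satisfy the hypotheses of Lemma~\ref{pingpong}. Indeed, that lemma then
says that $B(\pi_L(\alpha))$ is nilpotent, which contradicts parts $(ii)$ and
$(iii)$ of Lemma~\ref{signature}.

{\em Case $(a)$.} Let $G/N$ be the given quotient. By $(ii)$, there is a
nonzero $b\in\J(\Q[G])\cap\Q[N]$. Lemma~\ref{signature}$(i)$ gives a large
element $\alpha\in\J(\Q[G])\cap\Q[N]$. Choose $f_1,f_2\in G$ whose images
freely generate a subgroup of $G/N$, and put $X=U=G/N$. Then $L=N$ contains
$\supp(\alpha)$. The free group $\gr(f_1,f_2)$ acts freely on $X$. Let $X_0$ be
a set of representatives of its orbits, and let $\xi\in X_0$. For $s\in S$, let
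$U_s$ be the union of the sets $wX_0$ over all reduced words $w$ that begin
with $s$. Then all hypotheses of Lemma~\ref{pingpong} hold.

{\em Case $(b)$.} Let $X$ be the given space. It has no isolated point $x$,
since otherwise $X\setminus\{x\}$, which has at least two points, could be
moved into $\{x\}$. So every nonempty open subset of $X$ is infinite. By
Lemma~\ref{signature}$(i)$, there is a large element $\alpha\in\J(\Q[G])$.
Start with $U=X$ and consider the elements $g\in\supp(\alpha)$ one at a time.
If $g$ moves a point of $U$, replace $U$ by a nonempty open subset such that
$gU\cap U=\emptyset$. In the end, every $g\in\supp(\alpha)$ either fixes $U$
pointwise or satisfies $gU\cap U=\emptyset$.

Choose five pairwise disjoint nonempty open subsets
$V_1^+,V_1^-,V_2^+,V_2^-,V_0$ of $U$, and let $\xi\in V_0$. For $i=1,2$ there
is $f_i\in G$ such that $f_i(X\setminus V_i^-)\subseteq V_i^+$. Then also
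$f_i^{-1}(X\setminus V_i^+)\subseteq V_i^-$. So the hypotheses of
Lemma~\ref{pingpong} hold with $U_{f_i}=V_i^+$ and $U_{f_i^{-1}}=V_i^-$. The
proof of Theorem~\ref{main} is complete.

\medskip
{\it Proof of Corollary~\ref{cor}.} $(i)$ In characteristic zero, the class of
groups with a semiprimitive group algebra is closed under directed unions, and
under extensions with finite or abelian quotient \cite[Chapter~7]{passman}. So
it contains the elementary amenable groups. By Maschke's theorem it also
contains the residually finite groups. Now apply Theorem~\ref{main}$(i)$.

$(ii)$ Let $Q$ be the image of the representation. By the Tits alternative
\cite{tits}, $R(Q)$ is virtually solvable and $Q$ contains a nonabelian free
subgroup. The Zariski closure of $R(Q)$ is virtually solvable and normal in the
closure of $Q$, so it meets $Q$ in $R(Q)$. Hence $Q/R(Q)$ is a linear group. It
contains a nonabelian free subgroup, and it has no nontrivial amenable normal
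subgroup. By \cite[Theorem~1.6]{BKKO}, a linear group with the latter property
is $C^*$-simple. So Theorem~\ref{main}$(iii)(a)$ applies.

$(iii)$ The group $G$ acts on the Bass--Serre tree of the amalgam, and on its
infinite space of ends. A basis of the topology is given by the sets of ends of
half-trees. There are two orbits of half-trees, and every half-tree contains
members of both. So any half-tree can be moved into any other. Every proper
closed set of ends lies in the set of ends of some half-tree. Hence the action
is extremely proximal, and Theorem~\ref{main}$(iii)(b)$ applies.

$(iv)$ Let $F$ be the free group on the set of orbits of $H$, and send $a_i$ to
the orbit of $i$. All the words $a_{\sigma(1)}\cdots a_{\sigma(n)}$, with
$\sigma\in H$, have the same image. So $G_n(H)$ maps onto $F$, which has rank
at least two, and the assertion follows from $(iii)$. $\qed$

\end{document}
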